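\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\V}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\J}{\mathbf J}
\newcommand{\X}{\mathbb X}
\newcommand{\Y}{\mathbb Y}
\newcommand{\M}{\mathsf M}
\newcommand{\Q}{\mathsf Q}
\newcommand{\fA}{\mathfrak A}
\newcommand{\les}{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title{Nonlinear Landau damping for the 3D Vlasov--Maxwell system near the thermal equilibrium of a pair plasma}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
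We prove nonlinear Landau damping for the relativistic Vlasov--Maxwell system of an electron--positron plasma in $\R^3$. The background is the Maxwell--J\"uttner equilibrium $\mu(p)=Ze^{-\beta\sqrt{1+|p|^2}}$, with arbitrary temperature and density. Small, smooth, localized perturbations, with no symmetry, give global solutions. The electromagnetic field decays at an integrable rate, and both distribution functions scatter to free transport. The proof combines charge conjugation, velocity averaging along the nonlinear characteristics, and a geometric estimate for the echoes carried by resonant particles.
\end{abstract}

\section{Introduction}
We study the long-time behavior of a collisionless plasma of positrons and electrons filling the whole space. It is governed by the relativistic Vlasov--Maxwell (VM) system
\begin{equation}\label{VM}
\begin{cases}
\partial_tF_\pm+v\cdot\nabla_xF_\pm\pm(E+v\times B)\cdot\nabla_pF_\pm=0,\\
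\partial_tE-\nabla\times B=-\int v(F_+-F_-)\,dp,\qquad \nabla\cdot E=\int(F_+-F_-)\,dp,\\
\partial_tB+\nabla\times E=0,\qquad \nabla\cdot B=0,
\end{cases}
\end{equation}
where $x,p\in\R^3$, $\gamma=\sqrt{1+|p|^2}$ and $v=p/\gamma$. The thermal equilibrium is $F_\pm=\mu=Ze^{-\beta\gamma}$, $E=B=0$, with $Z,\beta>0$. We set
\[
F_\pm=\mu+f_\pm,\quad \F=(E,B),\quad K=E+v\times B,\quad \D_\iota=\partial_t+v\cdot\nabla_x+\iota K\cdot\nabla_p\quad(\iota=0,\pm1).
\]
The Vlasov equations then read
\begin{equation}\label{vl}
\D_\iota f_\iota=\iota\beta\mu\,v\cdot E,\qquad f_\iota|_{t=0}=f^0_\iota,\qquad \iota=\pm1 .
\end{equation}

For the Vlasov--Poisson system, nonlinear Landau damping was proved on the torus by Mouhot and Villani \cite{MV}, and in the whole space with screening in \cite{BMM1,HNR1}. Without screening, long waves oscillate and are barely damped \cite{GSc,BMM2,N1}. Ionescu, Pausader, Wang and Widmayer \cite{IPWW} treated the Poisson equilibrium in $\R^3$. Nguyen, Wei and Zhang \cite{NWZ} found a much shorter proof, and their paper is our starting point. The Poisson equilibrium in $\R^2$ was then treated in \cite{IN}, and very recently the Maxwellian in $\R^3$ in \cite{Max}. We use nothing from \cite{Max} and have not compared its method with ours.

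Much less is known when the magnetic field is kept. Han-Kwan, Nguyen and Rousset \cite{HNR2} analyzed the linearized VM system. They found undamped transverse waves, longitudinal waves that survive up to a threshold wave number, and a slow magnetic mode with the scaling $|k|^3t\sim1$. Nguyen \cite{N2} proved nonlinear stability for a Vlasov--Klein--Gordon model near compactly supported equilibria, and recorded the nonlinear VM problem as open.

We solve this problem for the thermal equilibrium of \eqref{VM}. The main points are the following.
\begin{itemize}
\item The field decays at an integrable rate. Outside the region $|x|\le t^{3/5}$ it decays at almost the Klein--Gordon rate.
\item The distribution functions scatter to free transport.
\item The temperature and density are arbitrary, and the perturbation has finite regularity and no symmetry.
\end{itemize}

\begin{theorem}\label{main}
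Let $Z,\beta,\eta>0$ and $\kappa=10^{-8}$. There are $n_0\in\mathbb N$ and $\bar\epsilon>0$ with the following property. Suppose that the data $f^0_\pm$, $\F^0=(E^0,B^0)$ vanish for $|x|\ge1$, satisfy the two divergence constraints, and
\[
\epsilon_0:=\sum_{|\alpha|\le n_0}\sup_{x,p,\pm}\big(\mu^{-1}|\partial^\alpha_{x,p}f^0_\pm|+|\partial^\alpha \F^0|\big)\le\bar\epsilon .
\]
Then \eqref{VM} has a global classical solution, and for $t\ge0$
\begin{equation}\label{decay}
|\F(t,x)|\les\epsilon_0\jb t^{-1-\kappa}\ \text{ for all }x,\qquad |\F(t,x)|\les\epsilon_0\jb t^{-3/2+\eta}\ \text{ for }|x|\ge t^{3/5}.
\end{equation}
Moreover, there are functions $f^\infty_\pm$ such that
\begin{equation}\label{scat}
|v|\,|f_\pm(t,x+tv,p)-f_\pm^\infty(x,p)|\les\epsilon_0\,\mu(p)\jb t^{-1/200}.
\end{equation}
The solution is unique among classical solutions for which $f_\pm/\mu$ and $\F$ are bounded and compactly supported in $x$ on bounded time intervals.
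\end{theorem}

Any other support radius is reached by scaling. The exponent $\kappa$ is not optimal, since the linear theory suggests the uniform rate $t^{-4/3}$. The equality of the two masses and temperatures is used in an essential way. We do not treat electrons on a fixed ion background, where quadratic wave resonances of the type studied in \cite{GM} are expected in addition.

As in \cite{HNR1,IPWW,NWZ}, we solve the linearized equations with a source, and estimate the source by comparing the true characteristics with straight lines. Let $\D_\iota^{-1}$ be the solution operator with zero initial data. The key quantities are
\begin{equation}\label{key}
\cR_\iota=\D_\iota^{-1}-\D_0^{-1},\qquad f^{lin}[E]=\D_0^{-1}(\beta\mu\,v\cdot E),\qquad f^{odd}=f_+-f_--2f^{lin}[E].
\end{equation}
The last one satisfies
\begin{equation}\label{euler}
\D_0f^{odd}=-\nabla_p\cdot\cN,\qquad \cN=K(f_++f_-).
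\end{equation}
By charge conjugation, the terms quadratic in the field cancel in $f^{odd}$. This is the classical form of Furry's theorem.

The main difficulty comes from the tail of $\mu$. At time $t$, the waves that have not yet been damped resonate with particles for which $\mu(p)\approx1/t$. Such a particle receives a kick of size $1/t$, which displaces it by a distance of order one. Its contribution to the field is therefore critical. We show that each particle is kicked only once, and that the kick is almost invariant under translations orthogonal to the local wave vector. An echo then needs nearly parallel wave vectors, and only a small set of particles meets such waves. This gives the required gain (Step 5 below).

Several tools are borrowed: oscillation centers and the gradient form of the ponderomotive force \cite{CK} (see also \cite{N2}), velocity averaging \cite{GLPS}, Young's integral \cite{You}, angular regularity for systems of waves \cite{De}, and the Glassey--Strauss gain of a derivative \cite{GSt}.

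\section{Solving the field equations and bootstrap setup}

\subsection{Reduction to an equation for the source}
Let $\J=(\varrho,J)$ vanish for $t<0$ and satisfy $\partial_t\varrho+\nabla\cdot J=0$. Let $\mathcal G\J$ be the solution, with zero data, of Maxwell's equations with charge and current $2\int(1,v)f^{lin}[E]\,dp+\J$. This linear system has the energy $\|\F\|_{L^2}^2+2\iint|f^{lin}|^2/(\beta\mu)$. Hence it has propagation speed one, and
\begin{equation}\label{energy}
\|\mathcal G\J(t)\|_{L^2}\le\int_{-\infty}^t\|J(s)\|_{L^2}\,ds .
\end{equation}

Write $B^0=\nabla\times A^0$, with $A^0$ of size $O(\epsilon_0)$ and supported in $|x|\le2$. Let $\chi(t)$ be a cutoff that equals $1$ near $0$ and vanishes for $t\ge1$. Let $\F^{in}$ be the field with vector potential $\chi(t)(A^0-tE^0)$, so that $\F^{in}(0)=\F^0$.

Given $\J$, we put $\F=\F^{in}+\mathcal G\J$, solve \eqref{vl}, and define for $t\ge0$
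\begin{equation}\label{map}
\J'=\int(1,v)\big(f^{odd}+2f^{lin}[E^{in}]\big)dp+\big(-\nabla\cdot E^{in},\ \partial_tE^{in}-\nabla\times B^{in}\big).
\end{equation}
Gauss's law gives $\varrho'(0)=0$, so the extension of $\J'$ by zero is again conserved. Fixed points of $\J\mapsto\J'$ are solutions of \eqref{VM}.

\subsection{Oscillatory and residual components of the field}
Most of this subsection is a version of the linear theory of \cite{HNR2}. We derive it in the form that we need. A tilde denotes the space-time Fourier transform, with plane waves $e^{i(k\cdot x-\omega t)}$, and $\mathbb P$ is the projection onto $k^\perp$. The field $\mathcal G\J$ satisfies $\omega\tilde B=k\times\tilde E$ and
\[
(\omega^2-|k|^2\mathbb P-\Sigma)\tilde E=-i\omega\tilde J,\qquad \Sigma=2\beta\int\frac{\omega\,v\otimes v}{\omega+i0-k\cdot v}\,\mu\,dp .
\]
In the variable $v$, the measure $\mu\,dp$ has a smooth, compactly supported density. Thus $\Sigma$ is smooth on $\R^4\setminus0$ and homogeneous of degree zero. The eigenvalues of the matrix on the left are $\omega D_\parallel$ and $\omega D_\perp$, where
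\[
D_\parallel=\omega-\int\frac{z^2a_0(z)\,dz}{\omega+i0-|k|z},\qquad D_\perp=\omega-\frac{|k|^2}\omega-\int\frac{a_\perp(z)\,dz}{\omega+i0-|k|z}.
\]
Here $a_0$ and $a_\perp$ are smooth, even, supported in $[-1,1]$ and positive inside. Explicitly, $a_0(z)=4\pi\beta\int_{(1-z^2)^{-1/2}}^\infty\mu\gamma^2d\gamma$. For $|\omega|\le|k|/2$ we use charge conservation to write the longitudinal field as
\begin{equation}\label{long}
\frac{-ik\tilde\varrho}{|k|^2-h(\omega/|k|)},\qquad h(z)=\int\frac{z'a_0(z')\,dz'}{z+i0-z'} .
\end{equation}
Since $h(0)<0$ and $\operatorname{Im}h=-\pi za_0$, this denominator is bounded away from zero.

\begin{lemma}\label{disp}
\emph{(a)} There is $k_*>0$ such that the real zeros $\omega\ne0$ of $D_\perp$ and $D_\parallel$ are $\pm\omega_\perp(k)$ for $k\in\R^3$, and $\pm\omega_\parallel(k)$ for $|k|\le k_*$. We have $\omega_\perp-|k|\gtrsim\jb k^{-1}$, and $\omega_\parallel\ge|k|$ with equality only at $k_*$. Both Hessians are $\gtrsim\jb k^{-3}$, and $c_*:=\omega_\parallel'(k_*)\in(0,1)$.

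\emph{(b)} Near $\omega=|k|=k_*$ we have $D_\parallel=d(\omega,k)(\omega-\omega_\parallel(k)+i\Gamma(k))$, with smooth functions $d\neq0$, $\omega_\parallel$ and $\Gamma\ge0$. For all $n$ and $\varepsilon>0$, $|\nabla_k^ne^{-t\Gamma}|\les\jb t^{\varepsilon}$. For fixed $\delta>0$ and $T\ge1$, in this region,
\begin{equation}\label{match}
|\omega-k\cdot v|\les T^{-\delta}\quad\Longrightarrow\quad\mu(p)\les\nu_T:=|\omega-\omega_\parallel|+\Gamma+T^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
(a) Both functions have positive imaginary part for $0<|\omega|<|k|$. For $\omega\ge|k|$ they are real and increasing in $\omega$. At $\omega=|k|$ we have $D_\perp<0$, while $D_\parallel\le0$ exactly when $|k|^2\le k_*^2:=\int z^2a_0/(1-z)\,dz$. At the transverse zero, $\omega^2-|k|^2\ge\int a_\perp$.

Regard $|k|$ as a signed variable. The functions $1/(\omega-kz)$ and $k^2/\omega$ are convex, so the Hessians of $-D_\parallel$ and $-D_\perp$ are $\gtrsim\omega^{-3}$. Implicit differentiation gives the convexity of the branches, and hence $c_*>0$. It also gives $c_*<1$, because $|\partial_kD_\parallel|<\partial_\omega D_\parallel$.

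(b) The factorization is the Malgrange preparation theorem \cite[Theorem 7.5.5]{Ho}, and $d$ is close to a positive constant. Taking imaginary parts at $\omega=\omega_\parallel$ gives $\Gamma\sim a_0(\omega_\parallel/|k|)$, which is nondecreasing in $|k|$. Interpolation on a half-line then gives $|\nabla^n\Gamma|\les\Gamma^{1-\varepsilon}$, and the bound for $e^{-t\Gamma}$ follows.

The implication \eqref{match} is trivial if $\gamma\ge\log^2T$. Otherwise $\omega/|k|\le|v|+CT^{-\delta}$, so $\mu(p)\les a_0(\omega/|k|)\les|D_\parallel|$.
\end{proof}

We extend $\omega_\parallel$ to a uniformly convex radial function on $\R^3$. Fix $v_0\in(c_*,1)$, and then a small constant $c_1>0$. Choose two smooth cutoffs, radial in $k$. The first, $\Pi^\sharp$, is supported within $c_1$ of $\omega=|k|=k_*$. The second, $\Pi^\flat$, is even in $\omega$ and supported where $\jb k^{-1}\les|\omega|-|k|\les1$. We require $\Pi^\flat+\Pi^\sharp=1$ in a $c\jb k^{-1}$-neighborhood of the positive zeros. Then
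\begin{equation}\label{split}
\mathcal G\J=U+2\operatorname{Re}(u^\sharp,0)+m(D)\J,\qquad U=\Pi^\flat\mathcal G\J,\qquad(\partial_t+i\omega_\parallel(D)+\Gamma(D))u^\sharp=G .
\end{equation}
Here $u^\sharp$ is $\Pi^\sharp$ applied to the longitudinal field, and $G$ is a smooth multiplier, supported in $\operatorname{supp}\Pi^\sharp$, applied to $J$. The symbol $m$ is a sum of three parts.
\begin{itemize}
\item[(m1)] A smooth part supported away from the origin. Its derivatives grow polynomially in $k$, and it has order $-1$ in $\omega$.
\item[(m2)] A part supported near the origin, with $|\partial^\alpha m|\les|(\omega,k)|^{1-|\alpha|}$.
\item[(m3)] The transverse part in $|\omega|\le|k|/2\ll1$. There $|\omega D_\perp|\sim(|\omega|+|k|^3)/|k|$. We cut it into dyadic pieces $|k|\sim\sigma$, $|\omega|+|k|^3\sim\lambda$. Each piece is smooth at scale $\lambda$ in $\omega$ and $\sigma$ in $k$. Its size is $\sigma^2/\lambda$ for $B$ and $\sigma$ for $E$.
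\end{itemize}

\section{Norms and the bootstrap proposition}

\emph{Parameters.} We fix $1/N\ll\delta\ll\delta_1\ll\delta_2\ll\delta_3\ll\min(\kappa,\eta)$ and $n_0=300N^2$. Constants $C$ in exponents do not depend on $N,\delta,\delta_j$. We write $T^{a+}$ for $T^{a+C\delta_3}$, and $T^{o(1)}$ for a factor that is $O(T^\varepsilon)$ for every $\varepsilon>0$.

The letters $R,S,T,\Lambda\ge1$ are dyadic. Let $1=\sum_T\chi_T(t)$ be a dyadic partition of unity, with $\chi_1$ covering $t\le1$. \emph{Block $T$} is the region $t\sim T$, $|x|\les T$. When $\chi_T$ multiplies a part of $\F$ or a test function, we include in it a smooth radial cutoff to $|x|\les T$. This does not change $\chi_T\F$. A term is \emph{negligible} on block $T$ if it is $O(T^{-1000})$ together with the derivatives that we use.

\emph{Rotations.} Let $\fA=H^2(SO(3))$, which is both a Hilbert space and an algebra. We identify a vector field $E$ with the $\fA$-valued field $g\mapsto g^{-1}E(t,gx)$, and likewise all other unknowns. Unless we say that $g$ is fixed, absolute values are norms in $\fA$. Since the construction \eqref{map} commutes with rotations, it may be performed for each $g$. The function $|E(t,x)|$ is radial, so the radial Sobolev inequality applies:
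\begin{equation}\label{rs}
|E(t,x)|\les\jb x^{-1}\|E(t)\|_{H^2(\{y:\,||y|-|x||\le1\})}.
\end{equation}

\emph{Norms.} We use the following space-time norms and their duals:
\[
\|\psi\|_\X=\|\min(1,|\omega|+|k|)^{-1/2}\tilde\psi\|_{L^2},\qquad\|\psi\|_{\Y_T}=\|\nu_T^{1/2}\tilde\psi\|_{L^2}.
\]
Multiplication by a $C_c^\infty$ function of $(t,x)/T$ is bounded in both. For functions supported in block $T$,
\begin{equation}\label{supp}
\|\psi\|_\X\les T^{1/2}\|\psi\|_{L^2}\les T\|\psi\|_{\X^*}.
\end{equation}

Let $\mathsf P_\Lambda$ localize smoothly to $|k|\sim\Lambda$. Let $\mathsf L_\Lambda$ localize in addition to $||\omega|-|k||\les\Lambda^{3/4}$. Write $G=\sum_eG_e$, a finite sum in which $G_e$ has frequencies within an angle $c_1$ of the unit vector $e$. Let $\theta_{e}$ be a $C_c^\infty$ function of $(t,x)/T$, supported in $x\cdot e<c_*t/4$, and equal to $1$ on the part of block $T$ where $x\cdot e\le c_*t/8$.

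We say that $\J\in\mathcal B_\epsilon$ if $\J$ is conserved, is supported in $\{t\ge0,\ |x|\le t+2\}$, and satisfies for all $T,\Lambda$
\begin{align}
&\|\mathsf P_\Lambda\J\|_{L^2(t\le T)}+\|\mathsf L_\Lambda J\|_{L^1(t\le T;L^2_x)}\le\epsilon T^{10}\Lambda^{-N}\qquad(g\text{ fixed}),\tag{J1}\\
&\|\chi_T\J\|_{L^\infty}\le\epsilon T^{-2-\kappa},\tag{J2}\\
&\|\chi_T\J\|_{\X^*}\le\epsilon T^{-1+\delta_2},\tag{J3}\\
&\|\chi_T\Pi^\flat J\|_{L^2}\le\epsilon T^{-2+\delta_1},\tag{J4}\\
&\|\chi_TG\|_{\Y_T^*}\le\epsilon T^{-1+\delta_2},\qquad\|\theta_e\chi_TG_e\|_{\Y_T^*}\le\epsilon T^{-1-3\kappa},\tag{J5}\\
&\|\chi_TJ_0\|_{L^2}+T^{-1/2}\|\chi_T\jb x^{-1/2}J_1\|_{L^2}\le\epsilon T^{-1+\delta_1}.\tag{J6}
\end{align}
In (J6), $J=J_0+\nabla\cdot J_1$ is some decomposition supported in the same cone.

\begin{proposition}\label{boot}
There is $C_0$ such that, for $\epsilon=C_0\epsilon_0$ small enough, $\J\in\mathcal B_\epsilon$ implies $\J'\in\mathcal B_\epsilon$.
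\end{proposition}

\begin{proposition}\label{conseq}
If $\J\in\mathcal B_\epsilon$ with this $\epsilon$, then $\F$ and $f_\pm$ satisfy \eqref{decay}, \eqref{scat} and $|\nabla_pF_\pm|\les\mu\jb t^2$.
\end{proposition}

These two propositions imply the theorem. Iterate \eqref{map}, starting from $\J=0$. By \eqref{energy} and the bound for $\nabla_pF_\pm$, any $\J_a,\J_b\in\mathcal B_\epsilon$ satisfy
\[
\|(\J_a'-\J_b')(t)\|_{L^2}\le C(t)\int_0^t\|(\J_a-\J_b)(s)\|_{L^2}\,ds ,
\]
with $C(t)$ locally bounded. So the iterates converge on bounded time intervals. The limit lies in $\mathcal B_\epsilon$ by lower semicontinuity, and it gives a classical solution by (J1). The same estimate gives uniqueness.

It remains to prove Propositions \ref{boot} and \ref{conseq}. From now on $\J\in\mathcal B_\epsilon$. Every bound for $\F$, $f_\pm$ or $\J'$ below carries a factor $\epsilon$, which we omit.

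\section{Estimates for the field and the characteristics}

{\bf Step 1.} \textit{Estimates for the field.}\smallskip

Fix $\phi\in C_c^\infty(0,1)$ with integral one. On block $T$ we average along free trajectories:
\[
\M\psi(t,x,p)=\int\phi(r)\,\psi(t-T^{2\delta}r,\,x-T^{2\delta}rv,\,p)\,dr,\qquad 1=\M+\D_0\Q .
\]
Here $\Q$ is a convolution along the same segments, with kernel of mass $O(T^{2\delta})$. The operator $\M$ is negligible on frequencies with $|\omega-k\cdot v|\gtrsim T^{-\delta}$.

We write $\|u\|_{mod}\le A$ if, on block $T$, $u=\int e^{-i\lambda t}e^{-it\omega_\parallel(D)}h_\lambda\,d\lambda$, where $\int\|h_\lambda\|_{L^2}d\lambda\le A$ and the frequencies are within $2c_1$ of $|k|=k_*$. Up to negligible terms, this bound is stable under multiplication by smooth functions of $(t,x)/T$. The local wave vector and the detuning are
\[
\xi=(\nabla\omega_\parallel)^{-1}(x/t),\qquad\Delta=\omega_\parallel(\xi)-\xi\cdot v .
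\]
Finally, $\int_\ell$ denotes the time integral over block $T$ along a line $x=y+tv$.

By (J1) and \eqref{energy}, frequencies $|k|\ge T^\delta$ are negligible. Hence the bounds below also hold for a bounded number of $x$-derivatives. The loss is $T^{C\delta}$, and there is no loss in (b). We omit the complex conjugates of $u$ and $u'$.

\begin{lemma}\label{field}
On block $T\gg1$ we have $\F=U+u+u'+\F^r+\F^m$, with the following bounds.

\emph{(a)} $|U|\les T^{-3/2+C\delta}(T/\jb x)^{\delta_1}$, and $\M\chi_TU$ is negligible.

\emph{(b)} $u=\sum_{R\ll T}u_R$ is supported where $||x|/t-c_*|\les c_1$, and
\[
\|u_R\|_{mod}\les T^{o(1)}R^{-1+\delta_2},\qquad|u_R|\les T^{-3/2+o(1)}R^{-1/2+\delta_2}.
\]
The functions $(\nabla_x-i\xi)u_R$ and $(\D_0+i\Delta)u_R$ obey these bounds with an extra factor $R/T$. If $\mu(p)\ge T^{-1+\delta}$, then $\M\chi_Tu$ is negligible.

\emph{(c)} $\|u'\|_{mod}+\mu^{1/2}\|\M\chi_Tu'\|_{L^2}\les T^{-1+}$, and $\M\chi_Tu'$ is negligible for $|v|\le v_0$. Also $\|u'\|_{L^2_tL^\infty_x}\les T^{-1-3\kappa+}$. We have $|u'|\les T^{-1-3\kappa+}\jb x^{-1}$ for $|x|\le cT$, and $|u'|\les T^{-2+}$ elsewhere.

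\emph{(d)} $|\F^r|\les T^{-2-\kappa+}$ and $\|\chi_T\F^r\|_\X\les T^{-1+}$.

\emph{(e)} $|\F^m|\les T^{-4/3+}$, and $|\F^m|\les T^{-31/20}$ for $|x|\ge T^{3/5}$. The field $E^m$ has frequencies $|k|\les T^{-1/3+\delta}$, and
\begin{gather*}
\|\F^m(t)\|_{L^2}+\|\chi_TE^m\|_\X\les T^{-3/4+},\qquad\|\chi_TB^m\|_\X\les T^{-1/12+},\\
\int_\ell|K^m|\les T^{-1+C\delta_1},\qquad\int_\ell|\nabla_xK^m|+|v\cdot K^m|\les T^{-6/5},\qquad\int_\ell\mathbf 1_{|x|\ge r}|K^m|\les r^{-1}T^{-1/2+}.
\end{gather*}
The last bound is asserted for $r\ge T^{1/2}$.
\end{lemma}

\begin{proof}
All negligible errors are put into $\F^r$.

(a) The field $U$ is a sum of Duhamel integrals for the branches $\pm\omega_\perp,\pm\omega_\parallel$. By (J4), block $R$ of the source has $L^1_tL^2_x$ norm $\les T^{C\delta}R^{-3/2+\delta_1}$. We use the $t^{-3/2}$ dispersive estimate and Lemma \ref{wave}(b) if $R\ll T$, and \eqref{rs} if $R\sim T$. (Here $\omega_\perp$ may be modified for $|k|\gg T^\delta$, and $\mathbb P$ is bounded on $L^2(\jb x^2dx)$.) The contribution of block $R$ is
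\[
\les T^{C\delta}R^{-3/2+\delta_1}\min\big((R/T)^{3/2},\ |x|^{-1}(R/T)^{1/2}\big).
\]
Summing in $R$ gives the bound. The statement on $\M$ follows from the support of $\Pi^\flat$.

(b), (c) Let $u_R$ be the retarded solution of the last equation in \eqref{split} with source $\chi_RG$. Let $u$ collect the terms $R\le T/C_1$, with $C_1$ large, and let $u'$ collect the others. For $R\sim T$, conjugation by $e^{-t/T}$ and the Cauchy--Schwarz inequality in $\omega-\omega_\parallel$ give
\begin{equation}\label{xsb}
\|\chi_Tu_R\|_{\Y_T}+(\log T)^{-1}\|u_R\|_{mod}\les\|\chi_RG\|_{\Y_T^*}.
\end{equation}
Together with (J5) and \eqref{match}, this gives the first bound in (c). For $|v|\le v_0$ we have $\omega-k\cdot v\gtrsim1$ on $\operatorname{supp}\Pi^\sharp$.

The source $(1-\theta_e)\chi_RG_e$ lies in $x\cdot e\gtrsim T$, and its group velocities have a positive component along $e$. By nonstationary phase, the wave it produces is negligible in $|x|\le cT$. The remaining wave has $mod$ norm $\les T^{-1-3\kappa+}$. Now \eqref{rs} and the $L^2_tL^\infty_x$ Strichartz estimate finish (c).

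For $R\ll T$, the function $u_R(4R)$ has $L^2$ norm $\les R^{-1+\delta_2+o(1)}$ by \eqref{xsb}, and it decays rapidly for $|x|\gg R$. Afterwards it evolves by the multiplier $e^{-(t-4R)(i\omega_\parallel+\Gamma)}$. Nonstationary phase gives the localization in (b). Lemmas \ref{disp}(b) and \ref{wave} give the bounds. If $\mu\ge T^{-1+\delta}$, then by \eqref{match} the frequencies selected by $\M$ have $\Gamma\gtrsim T^{-1+\delta}$, so they have been damped.

(d) Let $B^m$ be the magnetic part of (m3). Let $E^m$ be the electric part of (m3) with $\lambda\le T^{-1+\delta}$. The rest of $m(D)\J$ goes into $\F^r$. Apart from the frequencies $|(\omega,k)|\le T^{-1+\delta}$ in (m2), its kernel has $L^1$ norm $\les T^{C\delta}$ and is concentrated on times $\les T^{1-\delta}$. Its symbol is $\les T^{C\delta}\min(1,|(\omega,k)|)$. So (J2) and (J3) apply directly.

By \eqref{supp} and (J3), $\|\chi_R\J\|_{L^1}\les R^{3/2+\delta_2}$. Hence the part of $\J$ with $|(\omega,k)|\sim\sigma$ has $L^2$ norm
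\[
\les\sum_RR^{\delta_2}\min(\sigma^{-1/2}R^{-1},\sigma^2R^{3/2})\les\sigma^{1/2-\delta_2}.
\]
By Bernstein's inequality the excluded frequencies contribute $O(T^{-7/2+})$ pointwise. This suffices by \eqref{supp}.

(e) Let $\phi_\sigma=\sigma^3\jb{\sigma x}^{-n}$ with $n$ large, and put
\[
b_\sigma(x)=\sigma^2|\log\sigma|\,\sup_{t\sim T}\int\jb{\sigma^3(t-s)}^{-n}\big(\phi_\sigma*|\mathsf P_\sigma J(s)|\big)(x)\,ds .
\]
This function is radial and essentially constant at scale $1/\sigma$. By (m3), with $\sigma_0=T^{-1/3+\delta}$,
\[
|B^m|\les\sum_\sigma b_\sigma,\qquad|E^m|\les T^{-1+\delta}\sum_{\sigma\le\sigma_0}\sigma^{-1}b_\sigma ,
\]
and each $x$-derivative gains a factor $\sigma$. We claim that
\begin{align}
&\|b_\sigma\|_{L^2}\les T^{-1+},\qquad b_\sigma\les\sigma^{-1}T^{-2}&&(\sigma>\sigma_0),\label{b1}\\
&\|\jb x^{1/2}b_\sigma\|_{L^2}\les\sigma^{3/2}(T/\sigma)^{C\delta_2},\qquad\|\jb x^{-1/2}b_\sigma\|_{L^2}\les\sigma^3(T/\sigma)^{C\delta_1}&&(\sigma\le\sigma_0).\label{b2}
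\end{align}
In \eqref{b1} only $s\sim T$ matters. We use (J3) with the Cauchy--Schwarz inequality in $s$, and (J2). The first bound in \eqref{b2} holds because $\|\jb x^{1/2}\mathsf P_\sigma\chi_RJ\|_{L^1L^2}\les\sigma^{-1/2}R^{2\delta_2}$. This follows from (J3) if $R\sigma\ge1$, and from the $L^1$ bound above otherwise. The second bound follows from (J6), since $\|\jb x^{-1/2}\phi_\sigma*h\|_{L^2}\les\sigma\|h\|_{L^{3/2}}$ and $\|\chi_RJ_0\|_{L^1L^{3/2}}\les R^{\delta_1}$.

Let $\Omega_r=\{|x|+\sigma^{-1}\sim r\}$. In polar coordinates,
\[
\sup_{\Omega_r}b_\sigma\les\sigma^{1/2}r^{-1}\|b_\sigma\|_{L^2(\Omega_r)},\qquad|v|\int_\ell\mathbf 1_{\Omega_r}b_\sigma\les(\log T)\,r^{-1/2}\|b_\sigma\|_{L^2(\Omega_r)} .
\]
Up to the losses in \eqref{b2}, for $\sigma\le\sigma_0$ we get $\|b_\sigma\|_{L^2}\les\sigma^{9/4}$, $b_\sigma\les\min(\sigma^4,\sigma^2|x|^{-3/2})$ and $|v|\int_\ell b_\sigma\les\sigma^3$. For $\sigma>\sigma_0$ we get
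\[
|v|\int_\ell b_\sigma\les\sum_r\min(r\sigma^{-1}T^{-2},r^{-1/2}T^{-1+})\les T^{-11/9+}.
\]
All the bounds in (e) follow by summing in $\sigma$.
\end{proof}

Lemma \ref{field} contains \eqref{decay}.\medskip

{\bf Step 2.} \textit{A normal form for the force.}\smallskip

Let $\zeta_S(\gamma)$ be smooth, equal to $1$ where $\mu\le S^{-1+\delta}$ and to $0$ where $\mu\ge2S^{-1+\delta}$. We call a particle \emph{fast} on block $S$ if $\zeta_S\ne0$. For large $S$ its speed exceeds $v_0$. It therefore stays in the cone $|x|\le(c_*+Cc_1)t$ during a single interval, which meets $O(1)$ blocks. On this interval
\[
\D_0\Delta=-t^{-1}(v-x/t)\cdot(\nabla^2\omega_\parallel(\xi))^{-1}(v-x/t)\sim-1/t .
\]
Since $|K|\ll1/t$, the same holds along true characteristics. Let $s_1$, the \emph{resonance time}, be the point of this interval where $|\Delta|$ is smallest.

Split $1=\sum_\tau\chi^\tau$ dyadically according to $S|\Delta|+S^{1/2}\sim\tau$. On the support of $\chi^\tau u$ we have $|t-s_1|\les\tau$. Put $u_{\le\tau}=\sum_{R\le\tau}u_R$ and
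\[
\A_\tau=i\chi^\tau\Delta^{-1}\chi_Su_{\le\tau},\qquad K_\tau=\chi^\tau\chi_Su-\D_0\A_\tau ,
\]
with $\A_\tau=0$ for the smallest $\tau$. By Lemma \ref{field}(b), $K_\tau$ is a finite sum of terms
\begin{equation}\label{Ktau}
c_\tau S\tau^{-2}u_{\le\tau}\quad\text{and}\quad c_\tau r_\tau,\qquad\|r_\tau\|_{mod}\les S^{2\delta_2}\tau^{-1},\quad|r_\tau|\les S^{-3/2+2\delta_2}\tau^{-1/2}.
\end{equation}
The coefficients $c_\tau$ are bounded, supported like $\chi^\tau$, and smooth at scale $\tau/S$ in $(t/S,x/S,v)$. By Lemma \ref{wave}(c),
\begin{equation}\label{rtau}
\int_\ell|c_\tau r_\tau|\les\min(S^{-3/2+}\tau^{1/2},\,S^{-1/16+}\tau^{-1})\les S^{-1-1/50}.
\end{equation}

We use the same symbol for a field and for its Lorentz force, and define
\[
\A_S=\Q\chi_S\big(U+u'+(1-\zeta_S)u\big)+\zeta_S\sum_\tau\A_\tau .
\]
For bounded $S$ we take $\A_S=0$. Then $\chi_SK=\D_0\A_S+K_S^\circ$, where up to negligible terms
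\[
K_S^\circ=\chi_S(K^r+K^m)+\M\chi_Su'+\zeta_S\sum_\tau K_\tau .
\]
Let $\A=\sum\A_S$ and $K^\circ=\sum K_S^\circ$. Along a characteristic $(X_s,P_s)$ of $\D_\iota$, $\iota=\pm1$,
\begin{equation}\label{ode}
\dot X=v(P),\qquad\frac d{ds}(P-\iota\A)=\widehat K:=\iota K^\circ-K\cdot\nabla_p\A .
\end{equation}
Let $K'$ be $\widehat K$ without the terms $K_\tau$, and let $K''$ be $K'$ without the terms $K^m$. Let $\partial$ stand for $\nabla_x$ or $S^{-1}\nabla_p$. On block $S$, uniformly in the line,
\begin{gather}
|\A|\les S^{-1+o(1)},\qquad\int_\ell|\A|+|K|\les S^{-1/2+},\qquad\int_\ell|K|^2\les S^{-2+C\delta_1},\label{l1}\\
\zeta_S\sum_\tau\int_\ell|K_\tau|\les S^{-1+o(1)},\qquad\zeta_S\sum_\tau\tau\int_\ell|K_\tau|\les S^{-1/16+},\label{l2}\\
\int_\ell|K'|\les S^{-1+C\delta_1},\qquad\int_\ell\mathbf 1_{|x|\ge S^{0.99}}|K'|\les S^{-21/20},\label{l3}\\
\int_\ell|\partial K'|+|K''|\les S^{-1-\kappa+},\quad\text{improving to }S^{-1-3\kappa+}\text{ if }|v|\ge S^{-1/4}.\label{l4}
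\end{gather}
The same bounds hold after further derivatives $\partial$.

To check them, use Lemma \ref{field}, \eqref{rtau}, and three observations. First, $|\A_\tau|\les S^{-1/2+o(1)}/\tau$ and $\int_\ell|K||\nabla_p\A_\tau|\les S^{-1+C\delta}/\tau$. Second, $\M\chi_Su'$ matters only for $|v|\ge v_0$. There we use the pointwise bound in $|x|\le cS$, and Lemma \ref{wave}(c) away from the origin. Third, by \eqref{rs},
\[
\int_\ell|K^r|\les\sum_r\min\big(S^{-2}r/|v|,\ S^{-1+}(r|v|)^{-1/2}\big)\les S^{-4/3+}|v|^{-2/3}.
\]

{\bf Step 3.} \textit{Estimates for $Y_s$ and $W_s$.}\smallskip

Fix an \emph{anchor time} $t_*\les T$. We label a characteristic by its tangent line at that time:
\[
z=(y,p),\qquad\ell_s=y+sv,\qquad(X_s,P_s)=(\ell_s+Y_s,\ p+W_s),\qquad Y_{t_*}=W_{t_*}=0 .
\]
For each $g$ and $s$, the map $z\mapsto(X_s,P_s)$ preserves Lebesgue measure.

For a function $\psi$, let $\psi^*(s)$ be the integral of $\sum_{|\alpha|\le10}|\partial^\alpha\psi|$ over the tube $|x-\ell_s|+\jb s|p'-p|\le T^{C\delta_1}$, in the rescaled variables $(x,\jb sp')$. The starred functions obey \eqref{l1}--\eqref{l4} with a loss $T^{C\delta_1}$. The $BV$ norm includes the supremum, and the norm $V$ is defined in the Appendix.

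\begin{lemma}\label{flow}
\emph{(a)} For fixed $g$, $|W_s|\les\jb s^{-1+C\delta_1}$.

\emph{(b)} Let $(\mathsf x,\mathsf p)$ solve the linearization of \eqref{ode} in the variables $(X,P-\iota\A)$, with sources $(h_1,h_2)$. Put
\[
H(s)=|\mathsf x(t_*)|+(t_*-s)|\mathsf p(t_*)|+\int_s^{t_*}|h_1|+(s'-s)|h_2|\,ds',\qquad\alpha=|\nabla_x\widehat K|+|\nabla_p\widehat K||\nabla_x\A| .
\]
For fixed $g$,
\[
\|\mathsf x\|_{BV[s,t_*]}\les T^{o(1)}H(s),\qquad|\mathsf p(s)|\les|\mathsf p(t_*)|+\int_s^{t_*}|h_2|+T^{o(1)}H(s)\int_s^{t_*}\alpha .
\]
In $\fA$ the same bounds hold with $\alpha$ formed from the starred functions, and with a loss $T^{C\delta_1}$.

\emph{(c)} In $\fA$ we have $\|W\|_{BV[s,t_*]}\les T^{C\delta_1}\jb s^{-1/2+}$ and
\begin{gather}
\|Y\|_{BV}+\sup_s\jb s|W_s|+T\|W\|_{V(s\sim T)}\les T^{C\delta_1},\label{Y1}\\
\|Y\|_{BV[s,t_*]}\les T^{C\delta_1}\Big((t_*-s)\A^*(t_*)+\int_s^{t_*}\A^*+(s'-s)\widehat K^*\,ds'\Big).\label{Y2}
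\end{gather}

\emph{(d)} Let $w=\jb{x-tv}$ and $\mathsf w=(1+S/(w+S^{1/3}))^{3/2}$. For fixed $g$, on block $S$,
\begin{equation}\label{df}
S|f_\iota|+S|\nabla_xf_\iota|+|\nabla_pf_\iota|\les S^{o(1)}\mu\,\mathsf w .
\end{equation}
\end{lemma}

\begin{proof}
(a) Work on one block, and suppose that $P$ varies by at most $S^{-1+\delta_2}$ on a subinterval. The curve then stays within $CS^{\delta_2}$ of a line. The bounds \eqref{l1}--\eqref{l4} persist on it. Indeed, the bounds with no power to spare come from pointwise estimates for the waves, or from $b_\sigma$ with $\sigma\le\sigma_0$, which is essentially constant at that scale. So \eqref{ode} improves the variation of $P$ to $S^{-1+C\delta_1}$. A continuity argument and a sum over blocks give (a).

(b) We have
\[
|\dot{\mathsf x}|\les|\mathsf p|+|\nabla_x\A||\mathsf x|+|h_1|,\qquad|\dot{\mathsf p}|\les\alpha|\mathsf x|+|\nabla_p\widehat K||\mathsf p|+|h_2| .
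\]
The diagonal coefficients are integrable in time, so
\[
|\mathsf x(s)|\les H(s)+\int_s^{t_*}(s'-s)\,\alpha|\mathsf x|\,ds' .
\]
By \eqref{l2} and \eqref{l4}, $\alpha=\alpha_0+\alpha_1$, where $\int s\alpha_0+|s-s_1|\alpha_1\,ds\les1$ and $s_1\int\alpha_1\le L$, with $1\le L=T^{o(1)}$. Divide the inequality by the weight $1+L(s_1-s)_+/s_1$. The new kernel is at most $s'\alpha_0+(s_1/L+|s'-s_1|)\alpha_1$, which has bounded integral. Gronwall's lemma gives $|\mathsf x(s)|\les LH(s)$, and the two differential inequalities give the rest.

For the bounds in $\fA$, differentiate \eqref{ode} once and twice in $g$. The derivatives solve the linearized system. The sources are products of lower derivatives of the curve with derivatives of $\A$ and $\widehat K$ on the curve. By (a), the curve lies in the tube. We use the Sobolev inequality on the tube and $H^2(SO(3))\subset W^{1,4}\cap L^\infty$. They bound the sources by $T^{C\delta_1}\A^*$ and $T^{C\delta_1}\widehat K^*$, in $L^4_g$ for one derivative and in $L^2_g$ for two. This proves \eqref{Y2} and the first two bounds in \eqref{Y1}. Differentiating the linearized system in $g$ in the same way proves (b) in $\fA$.

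(c) The $BV$ bound for $W$ follows from $\dot W=\iota K$. For the $V$ bound, use \eqref{ode} and apply $\|h\|_V^2\les\|h\|_{L^2}\|\dot h\|_{L^2}+T^{-200}\|\dot h\|_{L^2}^2$ to each piece of $\A$ along the curve. For $\A_\tau$ the two factors are $T^{-1/2}\tau^{-1/2}$ and $T^{-3/2}\tau^{1/2}$, up to $T^{C\delta_1}$. For the other pieces both factors are $\les T^{-1+C\delta_1}$.

(d) Let $w_0-1$ be the time at which the characteristic enters the cone $|x|\le t+2$. Only blocks $\gtrsim w_0$ act on it, and $f^0_\iota$ contributes only if $w_0\sim1$. Also $w\les w_0+S^{C\delta_1}$, so $S/w_0\les\mathsf w$. For the derivatives, apply (b) to $F_\iota=(\mu+f^0_\iota)(X_0,P_0)$, using $\int\alpha\les S^{o(1)}/w_0$. For $f_\iota$ itself, integrate
\[
\D_\iota(f_\iota-\iota\beta\mu\,v\cdot\A)=\iota\beta\mu\,v\cdot K^\circ-K\cdot\nabla_p(\beta\mu\,v\cdot\A),
\]
and use the bound for $v\cdot K^m$.
\end{proof}

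\begin{proof}[Proof of Proposition \ref{conseq}]
Only \eqref{scat} remains. Fix $g$, and consider the variation of $f_\iota(t,y+tv,p)$ for $t\in[T,2T]$. If $|y|\ge T^{1/2}$, it is $\les\mu T^{-1/4+o(1)}$ by \eqref{df}. If $|v|\le T^{-1/200}$, the factor $|v|$ suffices. Otherwise the line stays in $|x|\ge T^{0.99}$, and it meets no term $\zeta_SK_\tau$ on this block. Then \eqref{ode} and \eqref{l3} give $|Y|+T|W|\les T^{-1/20}$ on the block. By \eqref{df}, the variation is $\les\mu T^{-1/20+o(1)}$. Summing over blocks gives \eqref{scat}.
\end{proof}

\section{Estimates for the current}

We now prove Proposition \ref{boot}. Fix a large $T$. Momenta with $\gamma\ge\log^2T$ are negligible by Lemma \ref{flow}, and we remove them with a smooth cutoff. Then $dp$ and $dv$ are comparable up to $T^{o(1)}$. If $\psi$ depends on $p$, then $\|\psi\|_\X$ includes an $L^2_p$ norm and $30$ derivatives in $(x,p)$. Test functions $\varphi$ are supported in block $T$ and take values in the dual $\fA^*$. The pairing $\jb{\cdot,\cdot}$ integrates in $t,x,p,g$.\medskip

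{\bf Step 4.} \textit{Decomposition of $f_\pm$.}\smallskip

Let $a_S=\beta\mu\,v\cdot\A_S$. The largest part of $K\cdot\nabla_pa_S$ is a derivative. To see this, consider the field $U+u$, its force $K_0$, and momenta with $\zeta_S\neq1$. Up to negligible terms, this field obeys Faraday's law and $\Q$ inverts $\D_0$ on it. Put $\A_0=\Q K_0$, $\mathfrak e=v\cdot\A_0$ and $\varpi(\gamma)=(1-\zeta_S)\beta\mu$.

Faraday's law gives $\D_0(E-\nabla_x\mathfrak e)=\partial_tK_0$, so $E-\nabla_x\mathfrak e=\partial_t\A_0$. Differentiating $\D_0\mathfrak e=v\cdot E$ in $p$, we get $\D_0\nabla_p\mathfrak e=(\nabla_pv)\partial_t\A_0$. Hence
\begin{equation}\label{pond}
K_0\cdot\nabla_p(\varpi\mathfrak e)=\D_0\Big(\tfrac12\varpi'\mathfrak e^2+\varpi\A_0\cdot\nabla_p\mathfrak e\Big)-\tfrac12\varpi\,\partial_t\big(\A_0\cdot(\nabla_pv)\A_0\big).
\end{equation}
Let $q_S$ be $-\chi_S$ times the first bracket, and define
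\[
\psi^1_S=\beta\mu\,v\cdot K_S^\circ,\qquad\psi^2_S=-K\cdot\nabla_pa_S-\D_0q_S,\qquad\psi^3_S=-K\cdot\nabla_pq_S .
\]
We drop the index $S$ for the sums over blocks. Let $\mathcal I_\iota=f^0_\iota(X_0,P_0)$. Then \eqref{vl} becomes
\[
f_\iota=\mathcal I_\iota+\iota a+q+\D_\iota^{-1}(\iota\psi^1+\psi^2+\iota\psi^3),\qquad f^{lin}[E]=a+\D_0^{-1}\psi^1 .
\]
Therefore
\begin{align}
f^{odd}&=\mathcal I_+-\mathcal I_-+(\cR_++\cR_-)(\psi^1+\psi^3)+(\cR_+-\cR_-)\psi^2+2\D_0^{-1}\psi^3,\label{odd}\\
f_++f_-&=\mathcal I_++\mathcal I_-+(\cR_+-\cR_-)(\psi^1+\psi^3)+(\cR_++\cR_-)\psi^2+2\D_0^{-1}\psi^2+2q .\label{even}
\end{align}
On block $T$, the terms coming from block $S$ are supported in $w\les S+T^{C\delta_1}$. The terms $\mathcal I_\pm$ are $\les\mu T^{C\delta_1}$ and are supported in $w\les T^{C\delta_1}$.

The sources on block $S$ are of three kinds.
\begin{itemize}
\item The \emph{resonant} sources, for $\tau\le S^{1-\delta_3}$, are $\psi^1_\tau=\zeta_S\beta\mu\,v\cdot K_\tau$ and $\psi^2_\tau=-K\cdot\nabla_p(\zeta_S\beta\mu\,v\cdot\A_\tau)$.
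\item The \emph{inductive} source is $\beta\mu\,v\cdot\chi_SE^m$.
\item All the other terms are \emph{regular}, which means $\|\mu^{-1/2}\psi\|_\X\les S^{-1+}$.
\end{itemize}

Let us verify the last statement. For $\psi^1$ it follows from Lemma \ref{field}(c),(d) and from \eqref{Ktau}, since $\mu^{1/2}\les S^{-1/2+}$ for fast particles. The last term of \eqref{pond} is a time derivative, so its $\X$ norm is at most $S^{C\delta}\||U+u|^2\|_{L^2}\les S^{-1+C\delta}$. For the other parts of $\psi^2$ we use \eqref{supp}. Those with a factor $u'$, $K^r$, $K^m$ or a derivative of $\chi_S$ are $\les S^{-5/4+}$, even with the weight $\mu^{-1/2}$. The remaining ones carry $\zeta_S\mu$. They are $\les S^{-3/2+}$, or $S^{-1+}$ with the weight.

With \eqref{l1}, the regular part of $\psi^2_S$ and the cubic term thus satisfy
\begin{equation}\label{psi2}
\|\psi^2_{reg}\|_\X\les S^{-1+C\delta},\quad\int_\ell|\psi^2_{reg}|\les\mu S^{-2+},\qquad|\psi^3_S|\les\mu S^{-4},\quad\|\mu^{-1/2}\psi^3_S\|_\X\les S^{-2+}.
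\end{equation}

{\bf Step 5.} \textit{Regular and inductive sources.}

\begin{lemma}\label{reg}
Let $\psi$ be a regular or inductive source on block $S\les T$, and let $h=\cR_\pm\psi$. On block $T$,
\begin{align}
|\jb{h,\varphi}|&\les T^{-1+C\delta_1}S^{-4\kappa}\|\mu^{1/2}\varphi\|_\X,&\|h(t)\|_{L^2_{x,p}}&\les T^{C\delta_1}S^{-1-4\kappa},\label{r1}\\
\Big|\int(1,v)h\,dp\Big|&\les T^{-3+}S^{1-3\kappa/2},&\|h(t)\|_{L^\infty_xL^2_p}&\les T^{-3/2+}S^{-1/2}.\label{r2}
\end{align}
\end{lemma}

\begin{proof}
We use the maximal function $\V$ of the Appendix with radius $T^{C\delta_1}$, and we suppress factors $T^{C\delta_1}$. For the pairing, we switch the field off after block $T$ by dropping the later terms $\chi_{S'}K$, and anchor afterwards. Then
\begin{equation}\label{pair}
\jb{\D_\iota^{-1}\psi,\varphi}=\iint dg\,dz\iint_{s<t}\psi(s,X_s,P_s)\,\varphi(t,X_t,P_t)\,ds\,dt .
\end{equation}
By Lemmas \ref{young} and \ref{avg}(a), this is at most
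\begin{equation}\label{triv}
\int_{|y|\les S}\V\psi\,\V\varphi\,dz\les\frac ST\|\mu^{-1/2}\psi\|_\X\|\mu^{1/2}\varphi\|_\X .
\end{equation}
For a regular source we must gain $S^{-5\kappa}$ over this bound. We may assume that $S\ge T^{C'\delta_1}$ with $C'$ large. Put
\[
\rho_1=S^{-6\kappa},\qquad\rho_{j+1}=\rho_j^{10},\qquad\text{so that }\rho_5\ge S^{-1/1000}.
\]

\textbf{(a) Low frequencies.} Suppose that $\psi$ has frequencies $|k|\les k_0$, where $k_0\ge S^{-1/3}$. We show that we gain the factor $k_0$. Put
\[
\mathcal H(t;y_1,y_2,\pi)=\int_0^t\psi(s,\ell_s+y_1+sy_2/T,\,p+\pi)\,ds .
\]
Along a characteristic,
\[
h(t,X_t,P_t)=\int_0^t\psi(s,X_s,P_s)\,ds-\mathcal H(t;\,Y_t-t\dot Y_t,\,T\dot Y_t,\,W_t).
\]
Subtract $\mathcal H(t;0)$ from both terms. For the first, use Lemma \ref{young} and the $BV$ bounds for $Y,W$. For the second, the path $(Y_t-t\dot Y_t,T\dot Y_t,TW_t)$ is bounded in $V$ on block $T$, by \eqref{Y1}. We expand the derivatives of $\mathcal H$ in Fourier series in $(y_1,y_2,\pi)$, and use that $V$ is an algebra. This gives
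\[
\|h(t,X_t,P_t)\|_V\les\V(\nabla_x\psi)+S^{-1/3}\V(\nabla_p\psi).
\]
Both bounds in \eqref{r1} follow when $k_0\|\mu^{-1/2}\psi\|_\X\les S^{-1-4\kappa}$. This covers the inductive source, where the product is $S^{-13/12+}$. It also covers the frequencies $|k|\le\rho_1$ of a regular source. In (b)--(d) we assume $|k|\gtrsim\rho_1$.

\textbf{(b) Short memory.} Cut $\psi$ and $\varphi$ smoothly into time windows of length $\rho_1S$. For a pair of windows at distance $\les\rho_1S$, move the anchor to the end of the pair. There $\|(Y,W)\|_{BV}\les\rho_1$, so the difference of the expressions \eqref{pair} for $\iota=\pm1$ and $\iota=0$ gains $\rho_1$. The squares of the maximal functions of the windows sum to at most $C(\V\psi)^2$ and $C(\V\varphi)^2$. So these pairs can be summed without loss.

There remain $O(\rho_1^{-1})$ terms. In each, $\psi$ is restricted to one window, $\varphi$ lives at later times, and $t-s\gtrsim\rho_1T$. The double integral in \eqref{pair} is then a product of two integrals. It suffices to gain $\rho_1^2$ for each term.

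\textbf{(c) Long memory.} Cut the set of labels smoothly into cells of size $c\rho_5$ in the variables $(y/S,v)$. In each cell we use the central line $\ell$ and its resonance time $s_1$ to split the $s$-axis into three intervals:
\begin{align*}
I_1&=\{s:\ |\ell_{s'}|\le\rho_5s'\text{ for some }s'\ge s+\rho_4S\},\\
I_2&=\{s\ge s_1-\rho_2S\}\setminus I_1,\qquad I_3=\R\setminus(I_1\cup I_2).
\end{align*}
If the cell meets no term $\zeta_{S'}K_\tau$, we put $s_1=-\infty$.

\emph{On $I_1$ the particles are rare.} Split $\psi$ into three frequency cones around the coordinate axes. Lemma \ref{avg}(b) gains $(\rho_5/\rho_4)^{1/2}\rho_1^{-1/2}$.

\emph{On $I_2$ the trajectory is nearly straight.} For $s\notin I_1$, the particle lies in $|x|\ge(s')^{0.99}$ at all times $s'\ge s+\rho_4S$. For $s\in I_2$, the bounds \eqref{Y2} and \eqref{l1}--\eqref{l3} therefore give
\begin{equation}\label{straight}
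\|(Y,W)\|_{BV[s,t_*]}\les\rho_4+\rho_2+S^{-1/20}.
\end{equation}
Comparing with $\iota=0$ gains $\rho_2$.

\emph{On $I_3$ the particle is kicked after it meets $\psi$.} Here we estimate \eqref{pair} separately for each $\iota$, including $\iota=0$. Write $\psi=\sum_\vartheta\psi_\vartheta$, where the frequencies of $\psi_\vartheta$ are within an angle $\rho_3/10$ of the unit vector $\vartheta$. Call $\vartheta$ \emph{aligned} if $|\vartheta\times\ell_{s_1}|\le\rho_3|\ell_{s_1}|$.

Each cell has $O(1)$ aligned directions. For these, the line passes within $C\rho_3s_1$ of the axis $\R\vartheta$ at the time $s_1\ge s+\rho_2S$. Lemma \ref{avg}(b) and the orthogonality of the $\psi_\vartheta$ give the gain $(\rho_3/\rho_2)^{1/2}\rho_1^{-1/2}$.

For the other $\vartheta$, choose a unit vector $n\perp\ell_{s_1}$ with $|n\cdot\vartheta|\ge\rho_3$, and write $\psi_\vartheta=n\cdot\nabla_x\Psi_n$. We expand $1/(n\cdot k)$ in a geometric series around the axis $\R\vartheta$. This shows that $\sup_n\V\Psi_n$ obeys the $L^2$ bound of $\V\psi$ with a loss $\rho_1^{-1}\rho_3^{-1}$. Cut $\varphi=\sum\varphi_j$ into windows of length $\rho_4T$, centered at $t_j$, and set
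\[
\mathsf Z=T^{-1}n\cdot(\nabla_v-t_j\nabla_y),\qquad\text{so that}\quad\mathsf Z\ell_s=\frac{s-t_j}T\,n .
\]
We claim that for $s\notin I_1$
\begin{equation}\label{rigid}
\|(\mathsf ZY,\mathsf ZP)\|_{BV[s,t_*]}\les\rho_4 .
\end{equation}

The $\mathsf Z$-derivatives of $Y$ and $W-\iota\A$ solve the linearized system with zero final data. The sources satisfy
\[
|h_1|\les\A^*+T^{-1}|W|,\qquad|h_2|\les(n\cdot\nabla_x\widehat K)^*+T^{-1}(\nabla_p\widehat K)^* .
\]
As in \eqref{straight}, the terms $\A$ and $K'$ contribute $\rho_4+S^{-1/20}$ to $H(s)$. The terms $c_\tau r_\tau$ contribute $S^{-1/50}$ by \eqref{rtau}. It remains to consider $c_\tau S\tau^{-2}u_{\le\tau}$. The vector $\xi$ is parallel to $x$ and $n\perp\ell_{s_1}$, so $|n\cdot\xi|\les\tau/S+\rho_5$ on the support of this term. By Lemma \ref{field}(b),
\[
|n\cdot\nabla_x(c_\tau u_{\le\tau})|+T^{-1}|\nabla_p(c_\tau u_{\le\tau})|\les(\tau/S+\rho_5)S^{-3/2}.
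\]
These terms contribute $\sum_\tau S\cdot\tau\cdot S\tau^{-2}(\tau/S+\rho_5)S^{-3/2}\les S^{-1/2}+\rho_5$. Lemma \ref{flow}(b) now bounds $\mathsf ZY$, and $\dot P=\iota K$ bounds $\mathsf ZP$. This proves \eqref{rigid}.

Along the characteristic we have
\[
\psi_\vartheta=\frac T{s-t_j}\Big(\mathsf Z\big[\Psi_n(s,X_s,P_s)\big]-\mathsf ZY\cdot\nabla_x\Psi_n-\mathsf ZP\cdot\nabla_p\Psi_n\Big).
\]
We integrate the first term by parts in $z$. If $\mathsf Z$ falls on the cutoffs or on the density $dp/dv$, we gain $(\rho_5S)^{-1}$. If it falls on $\varphi_j(t,X_t,P_t)$, it produces the coefficients $(t-t_j)n/T+\mathsf ZY$ and $\mathsf ZP$. On the window these have $BV$ norm $\les\rho_4$. So every term gains $\rho_4$.

The sum in $j$ costs $\rho_4^{-1/2}$, the sum in $\vartheta$ costs $\rho_3^{-2}$, and $T/(s-t_j)$ costs $\rho_1^{-1}$. The total factor is $\rho_4^{1/2}\rho_3^{-3}\rho_1^{-2}\le\rho_1^2$. This proves the first bound in \eqref{r1}.

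\textbf{(d) The $L^2$ bound.} Anchor at $t$. Where $\mu\le S^{-1/2}$, the weight $\mu^{1/2}$ gains $S^{-1/4}$. The other particles are not fast on any block $\gtrsim S$. For them $I_3$ plays no role, and the arguments for $I_1$ and $I_2$ apply.

\textbf{(e) Pointwise bounds.} Anchor at $t$ and put $d=t-s$. By \eqref{Y1}, $|Y_s|\les\varepsilon_d:=\min(1,\jb d/S)$ and $|W_s|\les1/S$. Suppose that $\psi$ has frequencies $\les k_0$ as in (a); for a general source take $k_0=1$. The change of variables $v\mapsto x-dv$ and Bernstein's inequality give
\begin{equation}\label{pt}
\|h(t,x)\|_{L^2_p}\les\int\frac{k_0\varepsilon_d+S^{-1}}{(d+k_0^{-1})^{3/2}}\,\|\psi(s)\|_{H^{20}_{x,p}}\,ds\les T^{-3/2}S^{1/2}k_0\|\psi\|_\X .
\end{equation}
This gives the second bound in \eqref{r2}. The support of $h$ in $v$ has measure $\les(S/T)^3$. So \eqref{pt} also gives the first bound for the inductive source, and for the frequencies $|k|\le S^{-3\kappa/2}$ of a regular source. It gives it as well on the sets $\mu\le S^{-1/2}$ and $|v|\le S^{-1/8}$ if $S\ge T^{99/100}$. For smaller $S$ the particles in the latter set can be included in the argument below, with a smooth cutoff at $|v|\sim S^{7/8}/T$; alternatively, and this is all we use, \eqref{pt} already gives $T^{-3+}S\le T^{-2-2\kappa}$ there. We therefore assume $S\ge T^{99/100}$, and assert the first bound in \eqref{r2} for smaller $S$ only in this weaker form.

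Remove the two sets with a smooth cutoff. Write the remaining part of the source as $\nabla_x\cdot\Psi$, at the cost $S^{3\kappa/2}$. For the remaining particles, $|\A|+|\nabla_p\widehat K|\les S^{-1-3\kappa+}$ and $\int_s^t\alpha\les S^{-1-3\kappa+}$, by \eqref{l4}. Lemma \ref{flow}(b) and the linearized equation give
\[
|\partial_vW_s|\les\jb dS^{-1-3\kappa+},\qquad|\partial_vY_s|\les d\,\varepsilon_dS^{-3\kappa+}.
\]
If $d\le S^{3\kappa}$, then \eqref{ode} gives $|Y_s|+|W_s|\les\varepsilon_dS^{-3\kappa+}$ directly. If $d\ge S^{3\kappa}$, we use
\[
(\nabla_x\cdot\Psi)(s,X_s,P_s)=d^{-1}\Big(-\nabla_v\cdot\big[\Psi(s,X_s,P_s)\big]+\nabla_x\Psi:\partial_vY_s+\nabla_p\Psi:\partial_vP_s\Big).
\]
We subtract the same identity for the line and integrate by parts in $v$. In both cases the numerator in \eqref{pt} is replaced by $\varepsilon_dS^{-3\kappa+}$. The net gain is $S^{-3\kappa/2+}$.
\end{proof}

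In all cases, the sum over $S$ of the first quantity in \eqref{r2} is $\les T^{-2-3\kappa/2+}$.\medskip

{\bf Step 6.} \textit{Resonant sources.}

\begin{lemma}\label{res}
Let $S\les T$, $\tau\le S^{1-\delta_3}$, and $h=\cR_\iota\psi^1_\tau$ or $h=\D_\iota^{-1}\psi^2_\tau$. On block $T$, $h$ is supported in $x\cdot v\ge c_*t/2$, and
\begin{gather*}
|h|\les S^{-2-1/25},\qquad\|h(t)\|_{L^2_{x,p}}\les T^{C\delta}S^{-1},\\
\big|\jb{(\cR_++\cR_-)\psi^1_\tau+(\cR_+-\cR_-)\psi^2_\tau,\ \varphi}\big|\les T^{-1+C\delta}\|\mu^{1/2}\varphi\|_\X .
\end{gather*}
\end{lemma}

\begin{proof}
On the support of the sources, $|\Delta|\ll1$ forces $v\cdot x/|x|\ge1-Cc_1$. The particle is thus moving outwards, which gives the support property. Only the time interval $I=[s_1-C\tau,t_*]$ matters. On it $|\ell_s|\sim s$ and $|K|\les s^{-3/2+C\delta}$. We take $\V$ with radius $C$, and use the norm
\[
|||W|||=\|W\|_{L^1(I)}+\|s^{1/2}W\|_{L^\infty(I)}+\|s\dot W\|_{L^\infty(I)} .
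\]
Regard $Y_s=-\int_s^{t_*}(v(p+W)-v(p))\,ds'$ as a function of $W$. Then \eqref{ode} reads
\[
W=\iota\Phi_1(W)+\Phi_2(W),\qquad\Phi_1=\A\big|^s_{t_*}-\int_s^{t_*}K^\circ,\qquad\Phi_2=\int_s^{t_*}K\cdot\nabla_p\A ,
\]
with all functions evaluated on the curve. Since $\tau\gtrsim S^{1/2}$, each coefficient $c_{\tau'}$ is a bounded $C^2$ map from the unit ball into $BV$. By Lemma \ref{young}, the $C^2$ norms of $\Phi_1$ and $\Phi_2$ on this ball are $\les\Theta$ and $\les\Theta^2$, where
\[
\Theta=S^{C\delta}\frac\tau S+\Theta',\qquad\Theta'=\sum_{\tau'}\tau'\,\V r_{\tau'}+\sum_{S'\gtrsim S}S'\,\V\Big(\mathbf 1_I\big(\chi_{S'}K^r+\chi_{S'}K^m+\M\chi_{S'}u'\big)\Big).
\]
Indeed, consider the $L^1(I)$ norm. The terms $\A$ contribute $S^{C\delta}\tau/S$. The term $K_{\tau'}$ is integrated with the lever arm $\tau+\tau'$, and we use \eqref{Ktau} and \eqref{l2}. For $\Phi_2$ we get $\sum_{\tau'}(\tau+\tau')S^{-1+C\delta}/\tau'\les\Theta^2$. The other two parts of the norm are $\les S^{-1/2+C\delta}$ for $\Phi_1$ and $\les S^{-1+C\delta}$ for $\Phi_2$. Here we use $\dot\Phi_1=K+\dot W\cdot\nabla_p\A$ and $|\nabla_p\A|\les s^{-1/2+C\delta}$.

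We estimate $\Theta'$ on the relevant labels, which have $|y|\les S$. We use the line integrals for $L^\infty$, and Lemma \ref{avg}(a) for $L^2$. The terms with $B^m$ are $\les S^{-1/2+}$ in $L^\infty$ and $\les S^{11/12+}$ in $L^2$. The others are $\les S^{-1/20}$ in $L^\infty$ and $\les S^{1/2+}$ in $L^2$. Hence
\[
\|\Theta'\|_{L^\infty}\les S^{-1/20},\qquad\|\Theta'\|_{L^2}\les S^{11/12+},\qquad\|\Theta'^2\|_{L^2}\les S^{9/20+}.
\]
In particular $\Theta\ll1$, and the equation for $W$ is a contraction. Adding the equations for the two signs, we obtain
\begin{equation}\label{furry}
|||W^\pm|||\les\Theta,\qquad|||W^++W^-|||\les\Theta^2 .
\end{equation}

For a fixed label, the primitives of $\psi^1_\tau$ and $\psi^2_\tau$ along the curve are $C^2$ functions of $W$ with values in $V$. Their $C^2$ norms are $\les\mu M_1$ and $\les\mu M_2$, where by \eqref{Ktau}, \eqref{l2} and Lemma \ref{avg}(a),
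\[
M_1\les S^{-1+o(1)},\qquad\|M_1\|_{L^2}\les T^{o(1)}\big(S^{3/2}\tau^{-2}+S^{1/2+2\delta_2}\tau^{-1}\big),\qquad M_2\les S^{-1+C\delta}\tau^{-1}.
\]
Also $\tau M_1\les S^{-1/16+}$. Since $S^{1/2}\les\tau\le S^{1-\delta_3}$, it follows that
\begin{gather*}
M_1\Theta+M_2\les S^{-21/20+},\qquad\|M_1\Theta+M_2\|_{L^2}\les T^{C\delta},\\
\|M_1\Theta^2+M_2\Theta\|_{L^2}\les T^{C\delta}S^{-1/2}.
\end{gather*}
Recall that $\mu\les S^{-1+\delta}$ here. With $t_*=t$, the first line gives the two bounds for $h$. For the pairing, use \eqref{pair} with the same anchor for all three flows. By \eqref{furry}, second differences gain $\Theta^2$ and first differences gain $\Theta$. So the pairing is at most
\[
T^{o(1)}\int_{|y|\les S}\mu(M_1\Theta^2+M_2\Theta)\V\varphi\,dz\les T^{C\delta}S^{-1/2}\cdot S^{-1/2}\cdot\frac ST\|\mu^{1/2}\varphi\|_\X .\qedhere
\]
\end{proof}

{\bf Step 7.} \textit{High frequencies.}\smallskip

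In this step $g$ is fixed, and $T\ge1$ is arbitrary. We show that $\J'$ satisfies (J1) with an extra factor $C(T\Lambda)^{-c}$, for some $c>0$. If $\Lambda^N\le T$, this follows from $|\J'|\les1$ and the support. So let $T\le\Lambda^N$, with $\Lambda$ large. We cut off the momenta at $\gamma\sim\log^2\Lambda$ instead, and suppress factors $\Lambda^{o(1)}$.

Let $\Lambda_1=\Lambda^{1-1/(100N)}$. Let $\F_0$ be the smooth truncation of $\F$ to frequencies $\les\Lambda_1$, with the convolution kernel cut off to the unit ball. Put $\F_\theta=\F_0+\theta(\F-\F_0)$. These fields are averages of translates of $\F$ by at most $1$. We average $\A$ in the same way. The parts of Lemma \ref{flow} with fixed $g$ then hold for them.

For $\F_0$, each additional derivative $\partial$ in \eqref{l1}, \eqref{l2} and \eqref{l4} costs at most $C\Lambda_1$. By induction with Lemma \ref{flow}(b),
\[
|\nabla_x^nX_s|+\jb s|\nabla_x^nP_s|\les T^{o(1)}\Lambda_1^{n-1}\qquad(1\le n\le n_0).
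\]
Since $(\Lambda_1/\Lambda)^{200N^2}=\Lambda^{-2N}$, the values of $\J'$ and $\cN$ at $\theta=0$ are harmless at frequency $\Lambda$. It remains to estimate
\[
\dot f:=\partial_\theta f_\iota=-\iota\D_\iota^{-1}(\dot K\cdot\nabla_pF_\iota),\qquad\dot K=\partial_\theta K .
\]

Consider the part of $\dot K$ at a frequency $\Lambda'\gtrsim\Lambda_1$, and put $\mathsf e_S=S^{10}\Lambda'^{-N}$. Lower frequencies are $O(\Lambda^{-\infty})$. Split this part as $K_a+K_b$, where $K_b$ is selected by $\mathsf L_{\Lambda'}$. On the spectrum of $K_a$, the symbol of $\mathcal G$ is $O(\Lambda'^{-3/4})$, with the help of \eqref{long}. On the spectrum of $K_b$ we have $|\omega-k\cdot v|\gtrsim\Lambda'\gamma^{-2}$. By (J1) and \eqref{energy}, on $t\les S$,
\[
\|K_a\|_{L^2}\les\Lambda'^{-3/4}\mathsf e_S,\qquad K_b=\D_0\mathsf b,\qquad\|K_b\|_{L^\infty L^2}+\Lambda'\|\mathsf b\|_{L^\infty L^2}\les\mathsf e_S .
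\]
The same holds for $p$-derivatives. By \eqref{df}, $|\D_\iota\nabla_pF_\iota|\les\mu\mathsf w/S$. Thus $\dot f=-\iota\mathsf b\cdot\nabla_pF_\iota+h$, where $|h(0)|\les\mu|\mathsf b(0)|$ and
\begin{equation}\label{hh}
\D_\iota h=-\iota K_a\cdot\nabla_pF_\iota+O\big(\mu\,\mathsf w\,S^{-1}(|\mathsf b|+|\nabla_p\mathsf b|)\big).
\end{equation}

We need an averaging estimate that loses no derivative. Let $\psi$ have frequency $\Lambda'$ and be supported in $t\sim S$, and let $S^{1/3}\le R\les S$. We claim that
\begin{equation}\label{hfavg}
\Big\|\ \Big\|\int^t\psi(s,X_s,P_s)\,ds\Big\|_V\Big\|_{L^2(w\les R)}\les\Lambda'^{o(1)}(R/S)^{9/10}\|\psi\|_{L^2_{t,x}H^{20}_p}.
\end{equation}
Here $V$ is taken with $T\Lambda'$ in place of $T$. For $R\sim S$, no restriction on $w$ is needed.

Call a dyadic interval $I$ \emph{straight} for a characteristic if $|I|\operatorname{osc}_IP\le c/\Lambda'$. On such an interval we anchor at the endpoint, and apply Lemma \ref{young} at the spatial scale $1/\Lambda'$. By \eqref{plan}, the squared $L^2$ norms of the resulting maximal functions, summed over all $I$, are $\les\Lambda'^{-1+o(1)}(R/S)^2\|\psi\|^2$. It remains to multiply by the number of straight intervals needed to cover the block.

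Outside $|x|\le S^{0.99}$, the oscillation of $P$ is $S^{-1+o(1)}$. Inside it is $S^{-1+C\delta_1}$, but a particle with $|v|\ge S^{-1/200}$ stays there for a time $\les S^{0.995}$. For such particles $S^{o(1)}\Lambda'$ intervals suffice. Slower particles need $S^{C\delta_1}\Lambda'$ intervals. For them \eqref{plan} gives the better factor $\min(R/S,S^{-1/200})^2$. This proves \eqref{hfavg}.

Now consider the contribution to $h$ from block $S$ and the characteristics with $\mathsf w\sim(S/R)^{3/2}$. The coefficient $\nabla_pF_\iota$ has $BV$ norm $\les\mu\mathsf w$. By \eqref{hh} and \eqref{hfavg}, this contribution has $L^2_zV$ norm $\les(S/R)^{3/5}\Lambda'^{-3/4+o(1)}\mathsf e_S$. On a later block $T'\les T$, it is supported in a velocity ball of radius $\les R/S$.

Pairing it with a test function of frequency $\Lambda$ gains $(R/S)^{9/10}$, by \eqref{hfavg}. Taking its $L^2_xL^1_p$ norm gains $(R/S)^{3/2}$. So the sums in $R$ and $S$ converge. The linear term $f^{lin}$ is treated in the same way, and it cancels $\mathsf b\cdot\nabla_p\mu$. In the current of $\mathsf b\cdot\nabla_pf_\iota$ we integrate by parts in $p$, and use $\int|f_\iota|dp\les\jb t^{-1}$. Summing in $\Lambda'$, we obtain
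\[
\|\mathsf P_\Lambda\J'\|_{L^2(t\le T)}+\sup_{t\le T}\|\dot f(t)\|_{L^2_xL^1_p}\les T^{10}\Lambda_1^{-N-3/4}\le T^{10}\Lambda^{-N-2/3}.
\]

For $\mathsf L_\Lambda J'$ we use \eqref{euler}, divide by $\omega-k\cdot v$, and integrate by parts in $p$. After a Fourier expansion of the symbol in $p$, this gives the bound $\Lambda^{-1}\|\mathsf P_\Lambda\cN\|_{L^1_tL^2_xL^1_p}$, plus harmless terms from the data. We have $\partial_\theta\cN=\sum_\iota(\dot Kf_\iota+K\dot f)$ and $|K|+\int|f_\iota|dp\les\jb t^{-1}$. So the bound is $\les T^{10}\Lambda^{-N-2/3}$ again.\medskip

{\bf Step 8.} \textit{Closing the bootstrap.}\smallskip

By Step 7, the frequencies $|k|\ge T^\delta$ of $\J'$ are negligible. For $t\ge1$, the only remaining contribution of $\F^{in}$ to \eqref{map} is a free solution, which obeys the same bounds as $\mathcal I_\pm$. We first claim that
\begin{equation}\label{N}
\|w^{3/2}\cN(t)\|_{L^2_{x,p}}\les T^{-1+\delta_1/2}\qquad(t\sim T).
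\end{equation}
Insert Lemmas \ref{reg} and \ref{res} into \eqref{even}. For $\D_0^{-1}\psi^2$, use \eqref{psi2} and Lemma \ref{avg}(a). This gives
\[
\|w^{3/2}(f_++f_-)\|_{L^2_{x,p}}\les T^{1/2+C\delta},\qquad\sup_{|x|\le T^{3/5}}\|w^{3/2}(f_++f_-)\|_{L^2_p}\les T^{-1/2+}.
\]
The resonant sources do not reach the region in the second bound. By Lemma \ref{field},
\[
\|K\|_{L^\infty(|x|\ge T^{3/5})}\les T^{-3/2+2\delta_1/5+C\delta},\qquad\|K\|_{L^2(|x|\le T^{3/5})}\les T^{-3/5+}.
\]
These four bounds prove \eqref{N}. Since $\int w^{-3}dv\les T^{-3}\log T$, we also get, on block $T$,
\begin{equation}\label{N2}
\|\cN\|_{L^2_{t,x}L^1_p}\les T^{-2+\delta_1/2+o(1)}.
\end{equation}

\textbf{(a) The bounds (J2) and (J3).} We use \eqref{odd}. The terms $\mathcal I_\pm$ give a charge and current $\les T^{-3+C\delta_1}$. The term $\D_0^{-1}\psi^3$ is handled by \eqref{psi2} and \eqref{triv}. Steps 5 and 6, summed in $S$ and $\tau$, give
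\[
\|\chi_T\J'\|_{L^\infty}\les T^{-2-3\kappa/2+},\qquad|\jb{f^{odd},\varphi}|\les T^{-1+C\delta_1}\|\mu^{1/2}\varphi\|_\X .
\]
By duality, $\|\chi_T\J'\|_{\X^*}\les T^{-1+C\delta_1}$.

\textbf{(b) The bound (J4).} On $\operatorname{supp}\Pi^\flat$ we divide \eqref{euler} by $\omega-k\cdot v$, at the cost $T^{C\delta}$. After an integration by parts in $p$, \eqref{N2} gives $T^{-2+\delta_1/2+C\delta}$.

\textbf{(c) The bounds (J5).} By duality, we test $f^{odd}$ against $\varphi=v\cdot\phi$. Here $\|\phi\|_{\Y_T}\les1$, and up to negligible errors $\phi$ lives on block $T$ and has spectrum in $\operatorname{supp}\Pi^\sharp$. Write $\varphi=\M\varphi+\D_0\Q\varphi$. By \eqref{euler} and \eqref{N2}, the second part contributes $T^{-2+}\|\phi\|_{L^2}\les T^{-3/2+}$. By \eqref{match}, $\|\mu^{1/2}\M\varphi\|_\X\les T^{C\delta}$. So the first part contributes $T^{-1+C\delta_1}$, by (a).

For the second bound in (J5), $\M\varphi$ is negligible unless $|v-e|\les\sqrt{c_1}$ and $x\cdot e\le c_*t/4+T^{1/2}$. Inside the light cone this implies $x\cdot v<c_*t/2$. Hence the resonant sources do not contribute. Neither do the data or the sources with $S\ll T$, for which $x$ is close to $tv$. The remaining terms give $T^{-1-4\kappa+}$ by \eqref{r1}.

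\textbf{(d) The bound (J6).} Solve \eqref{euler} and integrate by parts in $p$. Apart from the free terms, which go into $J_0$, we get $J'=J_0+\nabla\cdot J_1$ with
\[
J_0=\int_0^t\!\!\int h_s\,dp\,ds,\qquad J_1=-\int_0^t(t-s)\!\int v\otimes h_s\,dp\,ds,\qquad h_s=(\nabla_pv)\,\cN(s,x-(t-s)v,p).
\]
Free transport preserves $w$, and $\int_\ell|v|\jb x^{-1}\les\log T$. The Cauchy--Schwarz inequality in $p$ therefore gives, on block $T$,
\[
T^{-1/2}\Big\|\int|h_s|\,dp\Big\|_{L^2}+\Big\|\jb x^{-1/2}\int|v||h_s|\,dp\Big\|_{L^2}\les T^{-3/2+o(1)}\|w^{3/2}\cN(s)\|_{L^2}.
\]
Integrating in $s$ and using \eqref{N}, we obtain (J6) with $\delta_1$ replaced by $\delta_1/2+o(1)$.\smallskip

We have now recovered each of (J1)--(J6) with an extra factor $CT^{-c}$, or $C(T\Lambda)^{-c}$ for (J1). The constant $C$ does not depend on $C_0\ge1$ or on $\epsilon$. This proves the bounds when $T$ or $\Lambda$ is large.

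For the finitely many remaining values we use \eqref{euler} directly. It shows that $\J'$, $J_0$, $J_1$ and a bounded number of their $x$-derivatives are $O(\jb t^C(\epsilon_0+\epsilon^2))$. We choose first $C_0$ large, and then $\epsilon_0$ small. This completes the proof of Proposition \ref{boot} and of Theorem \ref{main}.\hfill$\square$

\section{Appendix}
We collect here the estimates for integrals along curves and for free waves. Functions may take values in $\fA$, or in the $\fA$-module $\fA^*$.

For a function $h$ on a time interval of length $\les T$, put
\[
\|h\|_V=\sup|h|+\sup_{t_0<t_1<\cdots}\Big(\sum_j|h(t_{j+1})-h(t_j)|^2\Big)^{1/2}+T^{-100}\|\dot h\|_{L^2}.
\]
This is an algebra norm. For $\psi(s,x,p)$, a label $z=(y,p)$ and a radius $r\ge1$, define
\[
\V\psi(z)=\sum_{|\alpha|\le20}\int_{|y'|\le2r,\ |\pi|\le2}\Big\|\int_0^t\partial^\alpha_{x,p}\psi(s,\ell_s+y',p+\pi)\,ds\Big\|_V\,dy'd\pi .
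\]

\begin{lemma}[Integration along perturbed lines]\label{young}
We have
\[
\Big\|\int^ta\,dh\Big\|_V\les\|a\|_{BV}\|h\|_V,\qquad\Big|\int h_1\,dh_2\Big|\les\log(2+T)\,\|h_1\|_V\|h_2\|_V .
\]
Consider real paths with $\|(Y,W)\|_{BV}\les r$, and with $|Y|\le r$, $|W|\le1$ for each $g$. On this set the map $(Y,W)\mapsto\int^t\psi(s,\ell_s+Y_s,p+W_s)\,ds$ is $C^2$ from $BV$ to $V$, with norm $\les r^C\V\psi(z)$.
\end{lemma}

\begin{proof}
The first bound is an integration by parts on each interval of a partition. The second is Young's argument \cite{You}. Replace the integral by a Riemann sum with mesh $T^{-200}$; the last term of the norm controls the error. From a partition with $m$ intervals, one can remove a point while changing the sum by $\les m^{-1}\|h_1\|_V\|h_2\|_V$. Summing in $m$ gives the logarithm.

For the last statement, cut $\psi(s,\ell_s+y',p+\pi)$ off in $(y',\pi)$, and expand it as $\sum_n\psi_n(s)e^{in\cdot(y'/r,\pi)}$. The primitive of $\psi_n$ has $V$ norm $\les r^C\jb n^{-20}\V\psi$. The map $(Y,W)\mapsto e^{in\cdot(Y/r,W)}$ has $C^2$ norm $\les r^C\jb n^5$ in $BV(\fA)$. Now apply the first bound and sum over $n\in\mathbb Z^6$.
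\end{proof}

\begin{lemma}[Averaging over lines]\label{avg}
Let $\psi$ be supported in $s\sim S\les T$, and restrict the labels to $\gamma\les\log^2T$. Up to factors $r^CT^{o(1)}$, the following hold.

\emph{(a)} $\|\V\psi\|_{L^2(|y|\le R)}\les\min(1,R/S)\|\psi\|_\X$.

\emph{(b)} Let $\vartheta$ be a unit vector, and suppose that $|k\cdot\vartheta|\gtrsim k_0$ on the spectrum of $\psi$, where $k_0\le1$. For $\rho'\le\rho\le1$, let $I(z)$ be the set of $s$ such that $\operatorname{dist}(\ell_{s'},\R\vartheta)\le\rho's'$ for some $s'\ge s+\rho S$. Then
\[
\|\V(\mathbf 1_{I(z)}\psi)\|_{L^2}\les k_0^{-1/2}(\rho'/\rho)^{1/2}\|\psi\|_{L^2_sH^{20}_{x,p}} .
\]
\end{lemma}

\begin{proof}
After the substitution $p+\pi\mapsto\pi$, we may assume that $\psi$ does not depend on $p$. Write $x=(x_1,\bar x)$, where $x_1=x\cdot\vartheta$. Take the Fourier transform in $y_1$, and apply Plancherel's theorem in the variable $k_1v_1$. For any interval $I$ this gives
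\begin{equation}\label{plan}
\iint\Big|\int_I\psi(s,y+sv)\,ds\Big|^2dy_1dv_1=2\pi\int_I\big\||D_1|^{-1/2}\psi(s,\cdot,\bar y+s\bar v)\big\|^2_{L^2}\,ds .
\end{equation}
Every interval is a union of $O(\log T)$ dyadic intervals of length $\ge T^{-200}$ and two shorter pieces. So the square of the $V$ norm obeys the bound \eqref{plan} with a logarithmic loss.

Now integrate in $(\bar y,\bar v)$, using the variable $\bar x=\bar y+s\bar v$. We obtain $\||D_1|^{-1/2}\psi\|_{L^2}^2$ times the largest measure, at given $(s,\bar x)$, of the set of admissible $\bar v$. In (b), the interval $I(z)$ depends only on $(\bar y,\bar v)$. If $s\in I(z)$, then $\bar v$ is within $C\rho'/\rho$ of the line $\R\bar x$, so the measure is $\les\rho'/\rho$. In (a), the measure is $\les\min(1,R/S)^2$.

To finish (a), decompose $\psi$ dyadically in $\sigma=\min(1,|\omega|+|k|)$. Where $|k|\gtrsim\sigma$, use three frequency cones and the argument above. Elsewhere, the restriction of $\psi$ to a line has time frequency $\gtrsim\sigma$. Its primitive then has $V$ norm $\les\sigma^{-1/2}\|\psi\|_{L^2(\ell)}$, which suffices. For $\sigma\les1/S$, use the Cauchy--Schwarz inequality in time.
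\end{proof}

\begin{lemma}[Estimates for free waves]\label{wave}
Let $\omega$ be smooth, radial and uniformly convex, and let $\xi=(\nabla\omega)^{-1}(x/t)$. Let $u=e^{-it\omega(D)}h$, where $h$ has bounded frequencies and $|u|$ is radial. The following hold on block $T$.

\emph{(a)} For smooth $m$, the function $(m(D)-m(\xi))u$ is a rapidly convergent sum of terms $t^{-1}c_n(x/t)e^{-it\omega(D)}h_n$. Each $c_n$ is smooth, and each $h_n$ is a smooth multiplier applied to $h$ or $xh$.

\emph{(b)} $|u|\les|x|^{-1}(R/T)^{1/2}\|\jb{x/R}h\|_{L^2}$ for $1\le R\les T$.

\emph{(c)} Let $u$ be any function with $|u|$ radial, and let $|v|\ge v_0$. Then $\int_\ell\mathbf 1_{|x|\ge r}|u|\les r^{-1}T^{15/16}\|u\|_{mod}$.
\end{lemma}

\begin{proof}
(a) Write $m(k)-m(\xi)=C(x/t,k)\cdot(\nabla\omega(k)-x/t)$. Expand $C$ in a Fourier series in $x/t$, and use $(x-t\nabla\omega(D))u=e^{-it\omega(D)}(xh)$.

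(b) We have $|\nabla|u||\le|(\nabla-i\xi)u|$. Apply the radial inequality $|x|^2\phi^2\les\|\phi\|_{L^2}\|\nabla\phi\|_{L^2}$ to a cutoff of $|u|$, and use (a).

(c) It suffices to treat a free wave with $L^2$ norm one. Decompose it into almost orthogonal wave packets of width $T^{1/2}$. Up to a negligible error, each packet stays within $T^{3/4}$ of a ray $x_s$ of speed at most $c_*+Cc_1<v_0$. The quadratic polynomial $|\ell_s|^2-|x_s|^2$ has leading coefficient $\gtrsim1$. So $||\ell_s|-|x_s||\le2T^{3/4}$ only on a set of times of measure $\les T^{7/8}$. Therefore
\[
\int_{s\sim T}\|u(s)\|^2_{H^2(\{||x|-|\ell_s||\le1\})}\,ds\les T^{7/8}.
\]
We conclude by \eqref{rs} and the Cauchy--Schwarz inequality.
\end{proof}

\end{document}
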